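\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[left=28mm,right=24mm,top=25mm,bottom=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\tr}{\operatorname{tr}}

\title{Uniformly distributed measures of codimension one\\ and stationary isothermic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A measure in $\R^N$ is uniformly distributed if all balls of a given radius centered on its support have the same mass. Equivalently, its support is a stationary isothermic set of the heat flow that starts from the measure. We classify, in every dimension, the uniformly distributed measures of codimension one. The support is a union of parallel hyperplanes, a sphere, the light cone of Kowalski and Preiss, or a family of equally spaced concentric spheres in $\R^3$, the last three possibly multiplied by a Euclidean factor. The theorem of Kowalski and Preiss treats the case where the mass is proportional to $r^{N-1}$. Here nothing is assumed about the mass function, or about the smoothness, connectedness or behavior at infinity of the support.

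\vskip 2ex
\centerline{\bf R\'esum\'e}
\vskip 1ex

Nous classifions, en toute dimension, les mesures uniform\'ement distribu\'ees de codimension un. Leur support est une r\'eunion d'hyperplans parall\`eles, une sph\`ere, le c\^one de Kowalski et Preiss, ou une famille de sph\`eres concentriques \'equidistantes de $\R^3$, \`a un facteur euclidien pr\`es.
\end{abstract}

\section{Introduction}

Let $N\ge2$ and $n=N-1$, and write $B_r(x)$ for an open ball in $\R^N$. A nonzero Radon measure $\mu$ with support $\Gamma$ is \emph{uniformly distributed} if there is a function $f:(0,\infty)\to(0,\infty)$ with
\begin{equation}\label{ud}
\mu(B_r(x))=f(r)\quad\mbox{for every }(x,r)\in\Gamma\times(0,\infty).
\end{equation}
Such a measure has polynomial growth, so the heat equation with initial datum $\mu$ has the solution
$$
u(x,t)=(4\pi t)^{-N/2}\int e^{-|x-y|^2/4t}\,d\mu(y).
$$
By the uniqueness of Laplace transforms, \eqref{ud} holds if and only if there is a function $a$ with
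\begin{equation}\label{iso}
u(x,t)=a(t)\quad\mbox{for every }(x,t)\in\Gamma\times(0,\infty).
\end{equation}
In other words, the heat source is a stationary isothermic set for the temperature that it produces.

Kirchheim and Preiss \cite{KiP} proved that $\mu$ is a constant multiple of the Hausdorff measure $\HH^k|_\Gamma$ for some integer $k$. We say that $\mu$ has \emph{codimension one} if $k=n$. In this case we always normalize it so that $\mu=\HH^n|_\Gamma$. Our main result lists all these measures.

\begin{theorem}\label{main}
A measure $\mu$ is uniformly distributed of codimension one if and only if $\mu=\HH^n|_\Gamma$, where $\Gamma$ is, up to a rigid motion, one of the following sets:
\begin{enumerate}[\rm (i)]
\item $Z\times\R^{n}$, where $Z$ is $\{0\}$, $\{0,d\}$, $d\Z$ or $d\Z\cup(d'+d\Z)$, with $0<d'<d/2$;
\item $\{x_1^2+\dots+x_{k+1}^2=R^2\}$, with $R>0$ and $1\le k\le n$;
\item $\{x_1^2+x_2^2+x_3^2=x_4^2\}$, with $N\ge4$;
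\item $\{(x_1^2+x_2^2+x_3^2)^{1/2}\in\mathcal L\}$, with $N\ge3$, where $\mathcal L$ is $\{d,2d,3d,\dots\}$ or $\{\frac d2,\frac{3d}2,\frac{5d}2,\dots\}$.
\end{enumerate}
Here $d$ is any positive number.
\end{theorem}

The sets (i) and (ii) satisfy \eqref{ud} because isometries act transitively on them. The cone (iii) is the example of \cite{Pr,KoP}, and (iv) is checked in Lemma \ref{spheres}. We do not know of an earlier appearance of the sets (iv). They are smooth and not homogeneous, and they have the same function $f$ as equally spaced hyperplanes.

Call a set \emph{relatively dense} if it meets every ball of some fixed radius. The necessity in Theorem \ref{main} splits into two statements, of which the second is the harder.

\begin{theorem}\label{sparse}
Let $\mu$ be uniformly distributed of codimension one. If $\Gamma$ is not relatively dense, then it is a hyperplane, a pair of parallel hyperplanes, or a set of type {\rm (ii)} or {\rm (iii)}.
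\end{theorem}

\begin{theorem}\label{dense}
Let $\mu$ be uniformly distributed of codimension one. If $\Gamma$ is relatively dense, then it is of type {\rm (i)} or {\rm (iv)}.
\end{theorem}

Uniformly distributed measures go back to Christensen \cite{Ch}. Their classification has been a standing problem since the case $f(r)=Cr^k$ became the central tool in Preiss's rectifiability theorem \cite{Pr}. The closest earlier result is due to Kowalski and Preiss \cite{KoP}: if $f(r)=Cr^n$, then $\Gamma$ is a hyperplane or the cone (iii). When codimension one is described in the literature as known, it is this power law case that is meant, and we use that theorem below. For general $f$, the paper \cite{KiP} proves that the support is analytic and classifies the measures on the line and the compactly supported ones in the plane. Laurain and Petrache \cite{LP} classified those with connected one-dimensional support. In higher codimension, Nimer \cite{Ni} built further cones with $f(r)=Cr^3$ from $2$-spheres. To our knowledge, the case of codimension one with general $f$ was open for every $N\ge3$. We make no claim about higher codimension.

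The viewpoint of stationary isothermic surfaces comes from Sakaguchi's work \cite{Sa} on parallel hyperplanes in layered conductors, which builds on \cite{MS,MPS}. There, a stationary isothermic surface yields parallel surfaces and a Weingarten relation through the short-time heat content of a ball touching the boundary. The leading coefficient of that heat content is a multiple of $\{\prod_j(1/r-\kappa_j)\}^{-1/2}$. One surface is first shown to be flat, and the resulting one-dimensional solution then determines the remaining interface. Our proof has two similar steps, with two differences.

First, our balls are centered on the heat source, so none of them touches it from outside. We use an oscillating exponential rather than a decaying one. This detects every tangency between a sphere and $\Gamma$, with the same coefficient as above, but two tangencies at mirror points may now cancel. Cancellation at mirror points was exploited for spherical means by Agranovsky and Quinto \cite{AQ}. Second, $\Gamma$ is not a graph, and no Bernstein theorem applies. We find a flat limit of translates of $\Gamma$ by counting normal rays: each reflection at a curved part of $\Gamma$ needs a nearby focal point, and a normal line has at most $n$ of these. The count is a deterministic form of the mass transport principle.

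Section \ref{s2} collects the quoted results and proves the asymptotic formula. Section \ref{s3} proves Theorem \ref{sparse} by the large-time expansion of \cite{KoP}. Section \ref{s4} finds the flat limit and deduces Theorem \ref{dense} from Theorem \ref{over}, which is proved in section \ref{s5}. Section \ref{s6} contains three auxiliary propositions, whose proofs use nothing after Lemma \ref{limits}.

\section{Preliminaries}\label{s2}

Let $\alpha_n$ be the volume of the unit ball of $\R^n$. We quote two results.

\begin{proposition}[\cite{KiP}]\label{KiP}
Let $\mu$ satisfy \eqref{ud}. Then $\mu(B_s(x))\le5^N(s/r)^Nf(r)$ for $x\in\R^N$ and $0<r<s$. Moreover $\mu=c\,\HH^k|_\Gamma$ for an integer $k$ and some $c>0$, and $\Gamma$ is a real analytic $k$-dimensional submanifold near $\mu$-almost every point.
\end{proposition}

\begin{proposition}[\cite{KoP}]\label{KoP}
A nonzero measure satisfies \eqref{ud} with $f(r)=\alpha_nr^n$ if and only if it is $\HH^n$ restricted to a hyperplane or to a congruent copy of the cone {\rm (iii)}.
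\end{proposition}

From now on $\mu=\HH^n|_\Gamma$ is uniformly distributed. A point is \emph{regular} if $\Gamma$ is an analytic hypersurface near it. Regular points are dense in $\Gamma$. At a regular point $x$ with unit normal $\nu$, the second fundamental form $A$ is defined by writing $\Gamma$ as $x+p+(\frac12A(p,p)+O(|p|^3))\nu$ with $p\perp\nu$. We write $|A|^2=\tr A^2$, and $\|A\|$ for the operator norm.

\begin{lemma}\label{basic}
\begin{enumerate}[\rm (1)]
\item We have $f(r)/\alpha_nr^n\to1$ as $r\to0$, and $\mu(B_r(x))\le C(r^n+r^N)$ for all $x$ and $r$. No two smooth hypersurfaces contained in $\Gamma$ cross transversally.
\item If $\Gamma$ contains a nonempty open piece of a connected analytic submanifold, it contains the whole submanifold. If it contains an $n$-dimensional piece of a quadric that is irreducible over $\mathbb C$, it contains all real points of the quadric.
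\item There is a constant $c_0$, depending only on $f$, such that at every regular point
\begin{equation}\label{wein}
2|A|^2-(\tr A)^2=c_0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The limit is read off at a regular point, and the bound then follows from Proposition \ref{KiP}. At a crossing the density would be at least $2$.

(2) As $t\to0$ we have $a(t)\to\infty$, while $u(x,t)\to0$ for $x\notin\Gamma$. So $\Gamma$ is the common real zero set of the functions $u(\cdot,t)-a(t)$, which are entire on $\mathbb C^N$. The claims follow by analytic continuation.

(3) This relation appears in \cite{KoP}. Write $\Gamma$ locally as the graph of $h$ over its tangent plane. Then, as $t\to0$,
$$
\sqrt{4\pi t}\,a(t)=(4\pi t)^{-n/2}\int_{|p|<\delta}e^{-(|p|^2+h^2)/4t}\sqrt{1+|\nabla h|^2}\,dp+o(t)
=1+\frac t4\big(2|A|^2-(\tr A)^2\big)+o(t).
$$
Indeed, the Gaussian means of $\frac12|Ap|^2$ and of $A(p,p)^2/16t$ are $t|A|^2$ and $\frac t4((\tr A)^2+2|A|^2)$.
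\end{proof}

\begin{lemma}\label{limits}
Let $\mu_j(E)=\rho_j^{-n}\mu(x_j+\rho_jE)$, where either $\rho_j\equiv1$ or $\rho_j\to0$. A subsequence converges weakly to a measure $\mu_\infty$. The supports converge locally, and the heat solutions converge locally uniformly on $\mathbb C^N$ for each $t$. If $\mu_\infty\ne0$, then $\mu_\infty=\HH^n|_{\Gamma_\infty}$ is uniformly distributed. Its mass function is $f$ in the first case and $\alpha_nr^n$ in the second.
\end{lemma}

\begin{proof}
The upper bound in Lemma \ref{basic}(1) holds uniformly in $j$. It gives compactness and the convergence of the heat solutions. The mass functions $\rho_j^{-n}f(\rho_jr)$ converge to positive limits, which gives the convergence of the supports. Hence \eqref{iso} passes to the limit, and Proposition \ref{KiP} identifies $\mu_\infty$.
\end{proof}

We turn to the asymptotic formula. Fix a regular point $x$, with normal $\nu$ and second fundamental form $A$. Let $r>0$, and let $\omega$ be a unit vector with $\omega\cdot\nu\ne0$. Denote by $\Pi$ the orthogonal projection onto $\omega^\perp$, and put $\omega^*=\omega-2(\omega\cdot\nu)\nu$.

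We call $(x,\omega,r)$ a \emph{ray} if its \emph{foot} $y=x-r\omega$ is a regular point of $\Gamma$ and $\omega$ is normal to $\Gamma$ at $y$. Then $S$ denotes the second fundamental form at $y$ with respect to $\omega$. The \emph{focal points} of $y$ are the points $y+\omega/\kappa_j$, where the $\kappa_j$ are the nonzero eigenvalues of $S$. The ray is \emph{non-focal} if $I-rS$ is invertible, and then we set
$$
W=-S(I-rS)^{-1}.
$$
This is the differential at $x$ of the field of normal directions issuing from a neighborhood of $y$. Its nonzero eigenvalues are $(r-1/\kappa_j)^{-1}$. So $\|W\|^{-1}$ is the distance from $x$ to the nearest focal point of $y$.

Define a distribution $\DD_\omega$ on $\nu^\perp$ as follows. It is $0$ if $(x,\omega,r)$ is not a ray. For a ray, put $c_r=(2\pi r)^{n/2}e^{i\pi n/4}$ and
$$
\langle\DD_\omega,\phi\rangle=\frac1{c_r}\int_{\omega^\perp}\!\int_{\nu^\perp}\phi(P)\exp\frac i2\Big[(\omega\cdot\nu)A(P,P)-S(Q,Q)+\frac{|\Pi P-Q|^2}r\Big]dP\,dQ .
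$$
The inner integral decays rapidly in $Q$, because $\Pi:\nu^\perp\to\omega^\perp$ is invertible. For a non-focal ray, Fresnel's formula gives
\begin{equation}\label{fresnel}
\DD_\omega(P)=\frac{(-i)^k}{|\det(I-rS)|^{1/2}}\exp\frac i2\big[(\omega\cdot\nu)A(P,P)+W(\Pi P,\Pi P)\big],
\end{equation}
where $k$ is the number of negative eigenvalues of $I-rS$. For a focal ray, $\DD_\omega$ is a nonzero measure carried by a proper subspace.

\begin{proposition}\label{asym}
If $\omega\ne\pm\nu$, then $\DD_\omega+\DD_{\omega^*}=0$. Moreover $\DD_\nu+\DD_{-\nu}$ is a constant $M(r)$ that depends only on $f$ and $r$.
\end{proposition}

\begin{proof}
Take $x=0$ and $\nu=e_N$, and parametrize $\Gamma$ near $0$ by $x(p)=(p,h(p))$. Let $\xi$ be the common tangential part of $\omega$ and $\omega^*$, so that $|\xi|<1$. Let $\phi\in C_0^\infty(\R^n)$. Choose $\beta\in C_0^\infty(\R)$ equal to $1$ near $\{\xi\cdot P:P\in\operatorname{supp}\phi\}$. For small $\varepsilon>0$ put
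$$
g_\varepsilon(z)=\int\phi(P)\,\beta\Big(\frac{\varrho-r}\varepsilon\Big)\exp i\Big(\frac{\varrho-r}{\varepsilon^2}-\frac{\xi\cdot P}\varepsilon\Big)dP,\qquad\varrho=|x(\varepsilon P)-z|.
$$
By \eqref{ud} and Fubini's theorem,
\begin{equation}\label{balance}
\int g_\varepsilon\,d\mu=K(\varepsilon)\int\phi(P)e^{-i\xi\cdot P/\varepsilon}dP,\qquad
K(\varepsilon)=\int\beta\Big(\frac{s-r}\varepsilon\Big)e^{i(s-r)/\varepsilon^2}df(s)=O(1).
\end{equation}
We claim that
\begin{equation}\label{claim}
\lim_{\varepsilon\to0}\varepsilon^{-n}\int g_\varepsilon\,d\mu=c_r\langle\DD_\omega+\DD_{\omega^*},\phi\rangle .
\end{equation}
This proves the proposition. If $\xi\ne0$, the right side of the first identity in \eqref{balance} is smaller than any power of $\varepsilon$. If $\xi=0$, it equals $K(\varepsilon)\int\phi$, and $K$ depends only on $f$, $r$ and $\beta$.

To prove \eqref{claim}, note that $g_\varepsilon(z)=0$ unless $||z|-r|\le C\varepsilon$. For such $z$, let $\zeta$ be the tangential part of $-z/|z|$. Up to a term independent of $P$, the phase is $(\zeta-\xi)\cdot P/\varepsilon$ plus a function whose $P$-derivatives are all uniformly bounded. The derivatives of the amplitude are uniformly bounded too. Integration by parts gives $|g_\varepsilon(z)|\le C_q(1+|\zeta-\xi|/\varepsilon)^{-q}$ for every $q$. Put $y=-r\omega$ and $y^*=-r\omega^*$. Since $|\xi|<1$, we obtain
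$$
|g_\varepsilon(z)|\le C_q\big(1+\operatorname{dist}(z,\{y,y^*\})/\varepsilon\big)^{-q}.
$$
By Taylor's formula, $g_\varepsilon(y+\varepsilon Y)=e^{-i\omega\cdot Y/\varepsilon}(G(Y)+o(1))$ locally uniformly in $Y$, where
$$
G(Y)=\int\phi(P)\beta(\xi\cdot P-\omega\cdot Y)\exp\frac i2\Big[(\omega\cdot\nu)A(P,P)+\frac{|\Pi(P-Y)|^2}r\Big]dP .
$$
The measures $\mu_\varepsilon=\varepsilon^{-n}\mu(y+\varepsilon\,\cdot)$ satisfy $\mu_\varepsilon(B_R(0))\le CR^N$ for $R\ge1$. Hence the contribution of $y$ to \eqref{claim} is the limit of $\int e^{-i\omega\cdot Y/\varepsilon}G\,d\mu_\varepsilon$, and the tails of this integral are uniformly small. There are three cases.

If $y\notin\Gamma$, the limit is $0$.

If $(x,\omega,r)$ is a ray, then $\omega\cdot Y/\varepsilon\to\frac12S(\Pi Y,\Pi Y)$ on the support of $\mu_\varepsilon$. The limit is then $c_r\langle\DD_\omega,\phi\rangle$.

In the remaining case, consider any convergent subsequence of $\mu_\varepsilon$. If $y$ is regular, the limit is carried by a hyperplane not orthogonal to $\omega$. If $y$ is not regular, it is carried by a cone (iii), by Lemma \ref{limits} and Proposition \ref{KoP}, since a flat limit would make $y$ regular by Proposition \ref{smooth}. In either situation, the points of the limit that are singular or have normal $\pm\omega$ form a closed null set. A small neighborhood of this set contributes little. Elsewhere the supports converge smoothly by Proposition \ref{smooth}, and one integration by parts shows that the integral tends to $0$.

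The point $y^*$ is treated in the same way, and \eqref{claim} follows.
\end{proof}

\begin{lemma}\label{mirror}
\begin{enumerate}[\rm (1)]
\item If $(x,\omega,r)$ is a non-focal ray with $\omega\ne\pm\nu$, then so is $(x,\omega^*,r)$. With stars marking its data,
$$
|\det(I-rS^*)|=|\det(I-rS)|,\qquad\|W\|+\|W^*\|\ge2|\omega\cdot\nu|\,\|A\|.
$$
\item If $M(r)\ne0$, then at least one of $(x,\pm\nu,r)$ is a ray. Each of them that is a ray is non-focal and satisfies
$$
(I-rS)^{-1}=I\pm rA,\qquad\DD_{\pm\nu}=(-i)^k|\det(I\pm rA)|^{1/2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The distribution $\DD_{\omega^*}=-\DD_\omega$ is a nonzero function, so it comes from a non-focal ray. Compare the moduli and the phases in \eqref{fresnel}, using $\omega^*\cdot\nu=-\omega\cdot\nu$.

(2) A singular term could only be cancelled by another singular term, and then the sum would not be a nonzero constant. Exponentials of distinct quadratic forms are linearly independent, so the same reasoning excludes a nonzero phase in \eqref{fresnel}. Thus $W=\mp A$. Finally, $(I-rS)^{-1}=I-rW$.
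\end{proof}

\section{Proof of Theorem \ref{sparse}: the first strategy}\label{s3}

We begin with an expansion that holds for every $\mu$ with $0\in\Gamma$. Put $Y=y/(2\sqrt t)$, and let $\mathbb E_t$ denote the mean with respect to the probability measure proportional to $e^{-|Y|^2}d\mu(y)$. By Proposition \ref{KiP}, $\mathbb E_te^{4|Y|}$ is bounded uniformly in $t$. For $x\in\Gamma$ and $X=x/(2\sqrt t)$, the identity $u(x,t)=u(0,t)$ reads $e^{|X|^2}=\mathbb E_te^{2X\cdot Y}$. Expanding as $t\to\infty$, we get
\begin{equation}\label{large}
b_t\cdot x+Q_t(x)=O(t^{-1/2}|x|^3),\qquad b_t=4\sqrt t\,\mathbb E_tY,\quad Q_t(x)=2\,\mathbb E_t(x\cdot Y)^2-|x|^2 .
\end{equation}
The forms $Q_t$ are bounded. If $\Gamma$ is not a hyperplane, it spans $\R^N$ by Lemma \ref{basic}(2), and then \eqref{large} shows that $b_t$ is bounded. In this case $b_t\to b$ and $Q_t\to Q$ along a sequence $t\to\infty$, and
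\begin{equation}\label{quad}
\Gamma\subset\{b\cdot x+Q(x)=0\}.
\end{equation}
It remains to show that $Q\ne0$.

Assume that $\Gamma$ is not relatively dense. Take points whose distance to $\Gamma$ tends to infinity, and translate their nearest points on $\Gamma$ to the origin. By Lemma \ref{limits} we obtain a measure $\mu_\infty$ with the same $f$ and with $0\in\Gamma_\infty\subset\{e\cdot x\ge0\}$, for some unit vector $e$.

If $\Gamma_\infty$ is not a hyperplane, apply the expansion to $\mu_\infty$. Since $b_t$ is bounded, $\mathbb E_t(e\cdot Y)\to0$. As $e\cdot Y\ge0$ and the third moments are bounded, we also have $\mathbb E_t(e\cdot Y)^2\to0$. Hence $Q(e)=-1$. In all cases, therefore, $\Gamma_\infty$ is one of the sets in Proposition \ref{quadrics}. For each of them, $f(r)\sim Cr^k$ as $r\to\infty$, with $0\le k\le n$.

Now return to $\mu$, and suppose that $\Gamma$ is not a hyperplane. The number $\tr Q_t=2\,\mathbb E_t|Y|^2-N$ depends only on $f$, and it tends to $k-N<0$. So $Q\ne0$ in \eqref{quad}, and Proposition \ref{quadrics} completes the proof.\qed

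\section{Proof of Theorem \ref{dense}: the second strategy}\label{s4}

\begin{proposition}\label{flat}
If $\Gamma$ is relatively dense, then some weak limit of translates of $\mu$ is carried by a set of type {\rm (i)} with $Z$ infinite.
\end{proposition}

\begin{proof}
By Lemma \ref{limits}, the weak closure of the translates of $\mu$ is compact. It consists of uniformly distributed measures with the same $f$ and with relatively dense supports. It contains a minimal nonempty closed set invariant under translations, and we replace $\mu$ by an element of that set. By Birkhoff's recurrence theorem \cite{GH}, for each weak neighborhood of $\mu$, the vectors $v$ for which $\mu(v+\cdot)$ lies in the neighborhood form a relatively dense set.

By Proposition \ref{planes}, it suffices to show that $A=0$ at all regular points. Suppose instead that the maximal rank of $A$ is $m\ge1$. We count certain rays of length about $T$ in two ways. The positive constants $c$ and $C$ below do not depend on $T$ or $v$.

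\medskip
\noindent\emph{Step 1: recurrent patches.}
Choose coordinates $(\eta,\ell,x_N)\in\R^m\times\R^{n-m}\times\R$ centered at a regular point of rank $m$. We arrange that the tangent plane there is $\{x_N=0\}$ and that the kernel of $A$ is the $\ell$-space. Over a small disc $\mathcal O$ of radius less than $1/4$, the set $\Gamma$ is the graph of a function $h$ such that, for some $\kappa_0>0$,
\begin{equation}\label{patch}
|\nabla h|<1/10,\qquad\|A\|>\kappa_0,\qquad|\det D^2_\eta h|>c .
\end{equation}
By recurrence and Proposition \ref{smooth}, there is a relatively dense set $\Lambda\subset\R^N$, with mutual distances at least $1$, that has the following property. For each $v\in\Lambda$, the regular part of $\Gamma$ contains the translate $U_v$ by $v$ of the graph of a function $h_v$ over $\mathcal O$, and $h_v$ is as close to $h$ in $C^{2m+6}$ as we wish. We require that \eqref{patch} hold for $h_v$. One more closeness condition, which depends only on $h$, is imposed in Step 3. Since $m$ is maximal, $D^2h_v$ has rank exactly $m$.

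\medskip
\noindent\emph{Step 2: few rays end near a focal point.}
Let $\mathcal R$ be the set of non-focal rays $(x,\omega,r)$ with $x\in\bigcup_vU_v$, $|\omega\cdot\nu|>1/2$ and $\omega\ne\pm\nu$. Near each of them, the foot $y$ and the end $x$ determine each other, with $\Pi\,dx=(I-rS)\,dy$. Thus $\mathcal R$ is an $n$-dimensional manifold and carries the measure
\begin{equation}\label{measure}
d\mathfrak m=d\mu(y)=\frac{|\omega\cdot\nu|}{|\det(I-rS)|}\,d\mu(x).
\end{equation}
By Lemma \ref{mirror}(1), the reflection $\omega\mapsto\omega^*$ is an involution of $\mathcal R$. It preserves $\mathfrak m$, by the second expression in \eqref{measure}.

Call a ray of $\mathcal R$ \emph{curved} if $\|W\|\ge\kappa_0/2$. By Lemma \ref{mirror}(1) and \eqref{patch}, the reflection of a ray that is not curved is curved. A curved ray ends within distance $2/\kappa_0$ of one of the at most $n$ focal points of its foot. The line of a ray in $\mathcal R$ meets the patch containing its end only once, because $|\nabla h_v|<1/10$. Since $\Lambda$ is separated, each $y$ is the foot of at most $C$ curved rays. The first expression in \eqref{measure} gives, for $T\ge1$,
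\begin{equation}\label{upper}
\mathfrak m\big(\{\mbox{curved rays with }|y|<6T\}\big)\le C\mu(B_{6T}(0))\le CT^N .
\end{equation}

\medskip
\noindent\emph{Step 3: the normals from one patch fill a large ball.}
We use the Gauss parametrization \cite{DG} in graph coordinates. Near the origin, $p=\nabla_\eta h_v$ and $\ell$ are coordinates. Since $D^2h_v$ has rank $m$, the functions
$$
\Phi_v=\nabla_\ell h_v,\qquad L_v=(\eta,\ell)\cdot\nabla h_v-h_v
$$
depend only on $p$. Differentiating $L_v$ gives $\eta=\nabla L_v-D\Phi_v^{\,\mathsf T}\ell$. With this value of $\eta$, the patch $U_v$ is parametrized near $v$ by
$$
X_v(p,\ell)=v+\big(\eta,\ \ell,\ p\cdot\eta+\Phi_v\cdot\ell-L_v\big).
$$
This map is affine in $\ell$. By Lemma \ref{basic}(2), $X_v(p,\ell)\in\Gamma$ for \emph{every} $\ell\in\R^{n-m}$. (If $m=n$, the variables $\ell$ and $\Phi_v$ are absent.) The vector $\mathbf n_v(p)=(-p,-\Phi_v(p),1)$ is normal to this extended sheet. The area element of the sheet is $|\mathbf n_v|\,|J_v|\,dp\,d\ell$, where
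$$
J_v=\det\big(D^2L_v-\ell\cdot D^2\Phi_v\big).
$$
Note that $J_v$ is a polynomial in $\ell$ of degree at most $m$, and that $|J_v(p,0)|\ge c$.

Consider the rescaled normal map
\begin{align*}
E_v(p,\lambda,\sigma)&=T^{-1}\big(X_v(p,T\lambda)-v\big)+\sigma\mathbf n_v(p)\\
&=\big(-D\Phi_v^{\,\mathsf T}\lambda-\sigma p,\ \lambda-\sigma\Phi_v,\ \sigma+(\Phi_v-D\Phi_v\,p)\cdot\lambda\big)+O(1/T).
\end{align*}
For $h$ itself, $\Phi$ and $D\Phi$ vanish at $0$. So the main term sends $(0,0,1)$ to $e_N$, with invertible differential. By the inverse function theorem there are boxes $\mathcal B'\subset\mathcal B$ centered at $(0,0,1)$ and a number $c_1\in(0,1)$ with the following property. If $h_v$ is close enough to $h$ and $T$ is large, then $E_v$ is a diffeomorphism on $\mathcal B$, with inverse bounded in $C^{2m+3}$, and
$$
E_v(\mathcal B)\supset B_{c_1}(e_N),\qquad E_v(\mathcal B')\subset B_{c_1/2}(e_N).
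$$

Each point $x$ of the ball $\mathbf B_v=B_{c_1T}(v+Te_N)$ is therefore of the form
$$
x=y_v(x)+r\,\omega_v(x),\qquad y_v=X_v(p,T\lambda),\quad\omega_v=\mathbf n_v/|\mathbf n_v| .
$$
Taking $\mathcal B$ small, we have $0<r\le2T$ and $\omega_v\cdot e_N>9/10$. We regard $J_v(p,T\lambda)$ as a function of $x\in\mathbf B_v$. Then
\begin{equation}\label{deriv}
|D\omega_v|\le C/T,\qquad|D^kJ_v|\le CT^{m-k}\quad(0\le k\le2m+2).
\end{equation}
The Jacobian of $(p,\ell,s)\mapsto X_v+s\mathbf n_v$ is comparable to $T^m$. Where $J_v\ne0$, it also equals $|\mathbf n_v|^2|J_v|\,|\det(I-rS)|$, with $S$ the second fundamental form of the sheet. Hence
\begin{equation}\label{det}
cT^m\le|J_v|\,|\det(I-rS)|\le CT^m .
\end{equation}

\medskip
\noindent\emph{Step 4: many rays are not curved.}
Let $V_v$ be the union of the patches $U_w$, $w\in\Lambda$, that lie in $\mathbf B_v$. We claim that, for large $T$,
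\begin{equation}\label{sample}
\int_{V_v}|J_v|\,d\mu\ge cT^N .
\end{equation}
First, let $\mathbf B_v'$ be the ball concentric with $\mathbf B_v$ of half the radius. Then
$$
\int_{\mathbf B'_v}|J_v|\,dx\ge cT^N\int_{\mathcal B'}|J_v(p,T\lambda)|\,dp\,d\lambda\,d\sigma\ge cT^N,
$$
because $J_v$ is a polynomial of bounded degree in $\lambda$ whose modulus at $\lambda=0$ is at least $c$. Next, cover $\mathbf B_v'$ by disjoint cubes of side $\sqrt T$ contained in $\mathbf B_v$. On each cube, \eqref{deriv} shows that $J_v$ differs by $O(1/T)$ from a polynomial $q$ of degree at most $2m+1$. By Markov's inequality, $|q|$ is at least half of its maximum over the cube on a ball of radius $c\sqrt T$ inside the cube. That ball contains at least $cT^{N/2}$ patches. So the integral of $|q|$ over the patches in the cube is at least $c$ times its integral over the cube. Summing over the cubes gives \eqref{sample}, since the errors total $O(T^{N-1})$.

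For almost every $x\in V_v$ with $J_v(x)\ne0$, the triple $(x,\omega_v(x),r)$ belongs to $\mathcal R$. Indeed, near such a point $y_v$ is a local diffeomorphism from the patch onto the sheet, so $y_v(x)$ is regular for almost every $x$. The ray is non-focal by \eqref{det}, and $|\omega_v\cdot\nu|>1/2$. The set where $\omega_v=\pm\nu$ is null, because $\|D\nu\|>\kappa_0>|D\omega_v|$ for large $T$.

Let $\mathcal G_v$ be the set of these rays. None of them is curved, since $\|W\|\le C/T$ by \eqref{deriv}. By \eqref{measure}, \eqref{det} and \eqref{sample},
$$
\mathfrak m(\mathcal G_v)\ge cT^{N-m}.
$$

A given ray lies in at most $CT^{n-m}$ of the sets $\mathcal G_v$. To see this, let it lie in $\mathcal G_v$ and have foot $y=X_v(p,\ell)$. The $(n-m)$-dimensional affine space $y+\ker S$ depends only on the ray, and it contains $X_v(p,0)$. This point is within distance $1$ of $v$ and within distance $CT$ of $y$. As $\Lambda$ is separated, the bound follows.

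The ball $B_T(0)$ contains at least $cT^N$ points of $\Lambda$. The union $\mathcal G$ of the corresponding sets $\mathcal G_v$ thus satisfies
$$
\mathfrak m(\mathcal G)\ge c\,T^N\,T^{N-m}\,T^{m-n}=cT^{N+1}.
$$
The reflections of the rays in $\mathcal G$ are curved, have feet in $B_{6T}(0)$, and form a set of the same measure. For large $T$ this contradicts \eqref{upper}.
\end{proof}

\noindent{\bf Completion of the proof of Theorem \ref{dense}.}
By Proposition \ref{flat} and Lemma \ref{limits}, $\mu$ has the same mass function as a set of type (i) with $Z$ infinite. Theorem \ref{over} below gives the conclusion.\qed

\section{An overdetermined problem with one-dimensional data}\label{s5}

We now determine the measures whose temperature $a(t)$ is that of a periodic family of parallel hyperplanes.

\begin{theorem}\label{over}
Let $Z$ be one of the infinite sets in {\rm (i)}, and suppose that $\mu$ has the same mass function as $\HH^n|_{Z\times\R^n}$. Then $\Gamma$ is of type {\rm (i)} or {\rm (iv)}.
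\end{theorem}

We first verify the example.

\begin{lemma}\label{spheres}
The sets {\rm (iv)} satisfy \eqref{ud}, with the same $f$ as $d\Z\times\R^n$.
\end{lemma}

\begin{proof}
The heat kernel factorizes, so by \eqref{iso} it suffices to treat $N=3$. Let $|x|=\rho\in\mathcal L$. By Archimedes' formula for spherical caps,
$$
\HH^2\big(\partial B_R(0)\cap B_r(x)\big)=\psi(R)+\psi(-R),\qquad\psi(R)=\frac{\pi R}\rho\big(r^2-(R-\rho)^2\big)_+ .
$$
The set $\mathcal L\cup(-\mathcal L)$ equals $\rho+d\Z$, except possibly for the point $0$, where $\psi$ vanishes. Therefore
$$
\mu(B_r(x))=\pi\sum_{j\in\Z}\Big(1+\frac{jd}\rho\Big)(r^2-j^2d^2)_+=\pi\sum_{j\in\Z}(r^2-j^2d^2)_+ .\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{over}]
The numbers $c_0$ and $M(r)$ can be computed on $Z\times\R^n$. This gives
$$
c_0=0,\qquad M(r)=\#\{z\in Z:|z|=r\}.
$$
If $A=0$ at all regular points of $\Gamma$, Proposition \ref{planes} applies. Otherwise, let $x$ be any regular point where $A$ has rank $m\ge1$.

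\medskip
\noindent\emph{Step 1: the principal curvatures.}
By Lemma \ref{mirror}(2), for one choice of sign, $(x,\pm\nu,r)$ is a ray for an unbounded set of $r$, and $S=\pm A(I\pm rA)^{-1}$. As $r\to\infty$, the operator $rS$ tends to the orthogonal projection onto the range of $A$. Relation \eqref{wein} at the foot says that $2|S|^2=(\tr S)^2$. Hence $2m=m^2$, that is, $m=2$. Relation \eqref{wein} at $x$ now shows that the two nonzero principal curvatures are equal. Call their value $\kappa$, and orient $\nu$ so that $\kappa>0$.

\medskip
\noindent\emph{Step 2: parallel surfaces.}
Put $\epsilon_\pm=1$ if $(x,\pm\nu,r)$ is a ray, and $\epsilon_\pm=0$ otherwise. When $M(r)\ne0$, Proposition \ref{asym} and Lemma \ref{mirror}(2) give
\begin{equation}\label{amp}
\epsilon_+(1+r\kappa)+\epsilon_-(1-r\kappa)=M(r)\in\{1,2\}.
\end{equation}
For $r\kappa>1$ this forces $\epsilon_+=\epsilon_-=1$ and $M(r)=2$. The set $d\Z\cup(d'+d\Z)$ has $M(d'+jd)=1$ for all $j\ge0$, so $Z=d\Z$. Then $M(r)=2$ for all positive $r\in d\Z$, and \eqref{amp} yields
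\begin{equation}\label{parallel}
x+s\nu\in\Gamma\quad\mbox{for every }s\in d\Z\mbox{ with }s\kappa\ne1 .
\end{equation}

\medskip
\noindent\emph{Step 3: the shape of a curved patch.}
Steps 1 and 2 apply at every point of a small connected patch $U$ around $x$. The Gauss image of $U$ is a surface $\Sigma$ in the unit sphere, and the support function $\gamma=x\cdot\nu$ is a function on $\Sigma$. The Gauss parametrization \cite{DG} writes the points of $U$ as
$$
\gamma\nu+\nabla\gamma+\ell,
$$
where $\ell$ ranges over an open subset of the normal space of $\Sigma$ in the sphere. Let $\mathrm{II}_\ell$ be the shape operator of $\Sigma$ in the direction $\ell$. Differentiating along $\Sigma$ and using $d\nu=-A\,dx$, we get
$$
\gamma I+\nabla^2\gamma-\mathrm{II}_\ell=-\kappa^{-1}I .
$$
Hence every $\mathrm{II}_\ell$ is scalar, and so is $\nabla^2\gamma$. It follows that $\Sigma$ is part of a round $2$-sphere, and that $\gamma$ is the restriction of an affine function.

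After a rigid motion, $\gamma$ is constant, and $\Sigma$ consists of vectors $(e\cos\theta,\sin\theta,0,\dots,0)$ with $e$ a unit vector in $\R^3$. Here $\theta\in[0,\pi/2)$ is fixed, and $\theta=0$ if $N=3$. Write $x'=(x_1,x_2,x_3)$. Points of $U$ are orthogonal to the tangent plane of $\Sigma$, so $x'$ is parallel to $e$. Thus the surface parallel to $U$ at distance $s$ lies in the quadric
$$
\mathcal Q_s=\big\{|x'|^2\cos^2\theta=(\gamma+s-x_4\sin\theta)^2\big\}.
$$
By \eqref{parallel} and Lemma \ref{basic}(2), $\Gamma$ contains $\mathcal Q_s$ for each $s\in d\Z$ with $s\kappa\not\equiv1$ on $U$.

If $\theta>0$, take such an $s\ne0$. The cones $\mathcal Q_0$ and $\mathcal Q_s$ cross transversally where $x_4\sin\theta=\gamma+s/2$ and $|x'|\cos\theta=|s|/2$. This contradicts Lemma \ref{basic}(1).

So $\theta=0$, and $U$ lies in a cylinder $\{|x'|=R\}$. Then $\Gamma$ contains all the cylinders $\{|x'|=|R+s|\}$ with $s\in d\Z$ and $R+s\ne0$. If $2R\notin d\Z$, two of them have distinct radii that exceed $d$ and differ by less than $d$. But $f(d)=\alpha_nd^n$, and by Archimedes' formula one such cylinder already has this area in a ball of radius $d$ centered on it. Hence $2R\in d\Z$, and $\Gamma$ contains a set $\Gamma'$ of type (iv). By Lemma \ref{spheres}, the nonnegative measure $\mu-\HH^n|_{\Gamma'}$ vanishes on all balls centered on $\Gamma'$. Therefore $\Gamma=\Gamma'$.
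\end{proof}

\section{Appendices}\label{s6}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

The first proposition upgrades the convergence in Lemma \ref{limits}.

\begin{proposition}\label{smooth}
Let $\mu_j\to\mu_\infty$ as in Lemma \ref{limits}, with supports $\Gamma_j$. Every regular point of $\Gamma_\infty$ has a neighborhood, depending only on $\mu_\infty$, with the following property. For large $j$, the part of $\Gamma_j$ in it is an analytic graph, and these graphs converge to $\Gamma_\infty$ in $C^\infty$.
\end{proposition}

\begin{proof}
Let the point be $0$, with tangent plane $\{x_N=0\}$, and write $x=(p,x_N)$. Put $\varphi_{j,t}=u_j(\cdot,t)-a_j(t)$, also for $j=\infty$. As $t\to0$, the functions $u_\infty(\sqrt tX,t)/a_\infty(t)$ tend to $e^{-X_N^2/4}$ with all derivatives. So we can fix $t$ such that $\varphi_{\infty,t}(0,\cdot)$ vanishes at $0$ to order one or two.

By the Weierstrass preparation theorem there is a polydisc $\mathcal P'\times\mathcal P$ in which, for large $j$, the function $\varphi_{j,t}$ is a unit times a monic polynomial $P_j$ in $x_N$ of that degree. The coefficients of $P_j$ are real and holomorphic in $\mathcal P'$, its roots lie in $\mathcal P$, and $P_j\to P_\infty$. Let $\mathcal V$ be the real part of the polydisc. We choose it so small that $\Gamma_\infty\cap\mathcal V$ is a single graph over its base.

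It suffices to find a holomorphic root $h_j$ of $P_j$ whose graph contains $\Gamma_j\cap\mathcal V$. Indeed, $\mu_j(\mathcal V)>0$ for large $j$, so $\Gamma_j$ then contains the whole real graph by Lemma \ref{basic}(2). The functions $h_j$ are bounded and holomorphic, so they converge in $C^\infty$ to the function defining $\Gamma_\infty$. In degree one the root is evident. Let therefore $P_j=(x_N-b_j(p))^2-q_j(p)$, and divide each $\varphi_{j,s}$, $s>0$, by $P_j$.

Suppose that some remainder $\alpha(p)x_N+\beta(p)$ is not identically zero. It vanishes on $\Gamma_j\cap\mathcal V$, which has dimension $n$. So $\alpha\not\equiv0$, and $x_N=-\beta/\alpha$ on a dense open subset of $\Gamma_j\cap\mathcal V$. By analytic continuation, $-\beta/\alpha$ is a root of $P_j$. Being bounded, it extends holomorphically, and it is the required root.

Suppose next that all remainders vanish. Then $\Gamma_j\cap\mathcal V$ is the real zero set of $P_j$, because $\Gamma_j$ is the common real zero set of the $\varphi_{j,s}$. If $q_j\equiv0$, take $h_j=b_j$. It remains to exclude that all remainders vanish and $q_j\not\equiv0$ for infinitely many $j$.

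In that case the remainders also vanish for $j=\infty$. Since $\Gamma_\infty\cap\mathcal V$ is a single graph, $q_\infty\equiv0$. As $\mu_j(\frac12\mathcal V)>0$, there are points $p_j$ in the base of $\frac12\mathcal V$ with $q_j(p_j)>0$. Dilate about $(p_j,b_j(p_j))$ at the scale $\delta_j=\sqrt{q_j(p_j)}+|\nabla q_j(p_j)|$, which tends to $0$. Since $D^2q_j\to0$, a subsequence of the rescaled functions $P_j/\delta_j^2$ tends to
$$
(X_N-e\cdot P)^2-c-g\cdot P,\qquad\sqrt c+|g|=1,
$$
in the variables $(P,X_N)$. The gradient of this polynomial does not vanish on its zero set. So the rescaled supports converge to that zero set, which is a parabolic cylinder or a pair of parallel hyperplanes. This contradicts Lemma \ref{limits} and Proposition \ref{KoP}.
\end{proof}

The second proposition treats quadrics.

\begin{proposition}\label{quadrics}
If $\Gamma$ lies in the zero set of a nonzero real polynomial $P$ of degree at most two, then $\Gamma$ is a hyperplane, a pair of parallel hyperplanes, or a set of type {\rm (ii)} or {\rm (iii)}.
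\end{proposition}

\begin{proof}
If $P$ is affine or reducible over $\mathbb C$, Lemma \ref{basic} shows that $\Gamma$ is one hyperplane or two parallel ones. Otherwise $\Gamma$ is the whole real zero set of $P$. After a rigid motion and multiplication by a constant,
$$
P=\sum_\lambda\lambda\,x_\lambda\cdot x_\lambda+c\qquad\mbox{or}\qquad P=\sum_\lambda\lambda\,x_\lambda\cdot x_\lambda+2x_N .
$$
Here $\lambda$ runs over the distinct nonzero eigenvalues of $H=\frac12D^2P$, and $x_\lambda$ is the component of $x$ in the corresponding eigenspace. Put $g=\frac12\nabla P$, $G=g\cdot g$ and $F=Hg\cdot g$. Relation \eqref{wein} becomes
$$
\big(2\tr H^2-(\tr H)^2\big)G^2+\big(2F\tr H-4\,Hg\cdot Hg\big)G+F^2=c_0G^3 .
$$
By irreducibility it holds on the complex quadric. Hence $G=0$ implies $F=0$ there. The numbers $X_\lambda=\lambda^2x_\lambda\cdot x_\lambda$ can take arbitrary complex values, and $F=\sum\lambda X_\lambda$.

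For the second form of $P$, we have $G=1+\sum X_\lambda$, and $P=0$ can always be solved for $x_N$. Taking one $X_\lambda$ equal to $-1$ and the others equal to $0$ gives $G=0\ne F$, a contradiction.

For the first form, $G=\sum X_\lambda$ and $P=c+\sum X_\lambda/\lambda$. Suppose that $c\ne0$ and that there are two eigenvalues $\lambda\ne\lambda'$. Then we can solve $P=0$ with $X_\lambda=-X_{\lambda'}\ne0$ and the others equal to $0$, and again $G=0\ne F$. So if $c\ne0$, there is only one eigenvalue, and $\Gamma$ is of type (ii). If $c=0$, then $\Gamma$ is a cone. Computing $f$ at its vertex and using Lemma \ref{basic}(1) gives $f(r)=\alpha_nr^n$, and Proposition \ref{KoP} applies.
\end{proof}

The last proposition is the flat case. It amounts to the classification on the line in \cite{KiP}, and we include the short argument.

\begin{proposition}\label{planes}
If $A=0$ at every regular point, then $\Gamma$ is of type {\rm (i)}.
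\end{proposition}

\begin{proof}
By Lemma \ref{basic}, $\Gamma$ is a locally finite union of parallel hyperplanes, say $\Gamma=Z\times\R^n$. Since the heat kernel factorizes, \eqref{iso} shows that all points of $Z$ see the same distances to the other points, counted with multiplicity. Assume that $Z$ has at least three points, and let $d'$ be the least distance.

If $d'$ occurs twice from each point, then $Z$ is an arithmetic progression. Otherwise each point has exactly one partner at distance $d'$, and gaps of length $d'$ alternate with longer gaps. Let $\delta$ be the infimum of the longer gaps, and choose one of them whose length $\delta'$ is less than $\delta+d'$. The distance $\delta'$ occurs from every point of $Z$. Points that are not neighbors are at distance at least $\delta+d'$, so every point borders a gap of length $\delta'$. Hence $Z$ is congruent to $d\Z\cup(d'+d\Z)$, with $d=d'+\delta'$.
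\end{proof}

\end{document}
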